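\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gc}{\mathfrak{c}}
\newcommand{\gd}{\mathfrak{d}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\chibar}{\overline{\chi}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
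\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{subsection}

\begin{document}

\title{A Honda--Tate theorem for Hilbert modular forms.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a $p$-adic field $k$, we determine the representations of $\PGL_2(k)$ which are local components of Hilbert modular forms of weight two. (For $k=\Q_p$ there are at most eight exceptional representations, which we decide only for forms occurring on Shimura curves.) Integrality and the Ramanujan bound turn out to be the only constraints. It follows that every abelian variety over a finite field is an isogeny factor of the Jacobian of a Shimura curve. We also determine the Hecke polynomials of Hilbert modular forms of any parallel weight at least two, and construct cuspidal representations of $\GL_{2g}$ of weight zero with an exactly prescribed principal series component.
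\end{abstract}

\maketitle

\section*{Introduction.}

Let $k$ be a finite extension of $\Q_p$ with residue field $\F_q$. We call an algebraic integer a {\em Weil integer of weight $w$} if all its conjugates have absolute value $q^{w/2}$. A {\em Weil character} will be a smooth character $\chi:k^\times\to\C^\times$ whose value on a uniformizer is a Weil integer of weight $1$. To such a character we attach the principal series representation
\[ \sigma(\chi)=\chi|\cdot|^{1/2}\boxplus\chibar|\cdot|^{1/2} \]
of $\PGL_2(k)$.

By the theorem of Honda and Tate, the Weil integers of weight $1$ are exactly the Frobenius eigenvalues of abelian varieties over $\F_q$. The roots of the Hecke polynomial of a weight two Hilbert newform at a good prime of norm $q$ are also Weil integers of weight $1$. One may ask for the converse in this setting too, and more generally for the list of all local components of these forms. Our main result gives this list (see Theorem \ref{main}).

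\begin{ithm}\label{thmA}
Let $\sigma$ be an irreducible smooth representation of $\PGL_2(k)$. If $k=\Q_p$, assume that $\sigma$ is not of the form $\eta\boxplus\eta$ with $\eta^2=1$. Then the following are equivalent.
\begin{enumerate}
\item {\bf (Local condition)} Either $\sigma$ is square integrable, or $\sigma\cong\sigma(\chi)$ for a Weil character $\chi$.
\item {\bf (Occurrence)} There are a totally real field $F$, a place $v$ with $F_v\cong k$, and a Hilbert newform $\pi$ over $F$, of weight two and trivial central character, with $\pi_v\cong\sigma$.
\item {\bf (Occurrence without complex multiplication)} There is such a $\pi$ which is moreover Steinberg at some finite place other than $v$.
\end{enumerate}
The excluded representations of $\PGL_2(\Q_p)$ are not components of any such newform which occurs on a Shimura curve.
\end{ithm}

For unramified representations this says the following. Let $a$ be a totally real algebraic integer with all its conjugates in $[-2\sqrt q,2\sqrt q]$, and assume that $a^2\neq 4p$ if $k=\Q_p$. Then $a$ is the eigenvalue of $T_v$ on a non-CM Hilbert newform of weight two, at a prime $v$ with completion $k$.

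For square integrable $\sigma$ the theorem has long been known, and follows from the trace formula \cite{clozel}. For principal series the trace formula shows that the local components are equidistributed \cite{serre}, \cite{shin}, but a single representation has Plancherel measure zero and is not detected. There are also $p$-adic globalization theorems \cite{calegari}, \cite{gk}, \cite{eg}. These are the closest to ours in method, but they prescribe a local Galois representation only up to a congruence. As far as we know, the exact set of local components has not been determined before for any $k$.

Forms with complex multiplication do not suffice. For example, let $a$ be a root of $X^3-7X+7$. Its conjugates lie in $[-2\sqrt7,2\sqrt7]$ and its $7$-adic valuation is $1/3$. At a good prime with completion $\Q_7$, the eigenvalue of a CM form of weight two is either zero or a $7$-adic unit. So $a$ is not such an eigenvalue, although by Theorem \ref{thmA} it is the eigenvalue of a non-CM form.

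Here is a geometric consequence (see Theorem \ref{shimura} and Corollary \ref{tower}).

\begin{ithm}\label{thmB}
Every abelian variety over $\F_q$ is an $\F_q$-isogeny factor of the Jacobian of the good reduction, at a prime of norm $q$, of a geometrically connected Shimura curve. Every abelian variety over $\F_{q^2}$ is an isogeny factor of all the Jacobians in some tower of curves attaining the Drinfeld--Vl\u{a}du\c{t} bound.
\end{ithm}

The proof of Theorem \ref{thmA} has three steps. First we construct an abelian variety over $k$, with real multiplication, whose Weil--Deligne representation is $\chi\oplus\chibar$. Honda--Tate theory provides the special fibre. We may not enlarge $k$, and $p$ may ramify in the field of multiplications, so neither a CM lifting (see \cite{cco}) nor the smoothness of a moduli space is available to lift it. Instead we choose a sufficiently general Hodge filtration and use $p$-adic Hodge theory, much as Volkov does in \cite{volkov}. Secondly, we note that having a given Weil--Deligne representation is an {\em open} condition on the $k$-points of a Hilbert--Blumenthal variety. Thus the theorem of Moret-Bailly, applied to these varieties as in Taylor's paper \cite{taylor}, gives an abelian variety over a totally real field which has exactly the required Weil--Deligne representation at $v$. Finally we apply potential automorphy, and descend to a decomposition field to recover the completion $k$.

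In weight greater than two we have no family of motives to which this argument applies. However, if $k$ is allowed to ramify, then CM forms suffice to give all Hecke polynomials (see Theorem \ref{weight}).

\begin{ithm}\label{thmC}
Let $\kappa\geq2$ be an integer. The polynomial $(X-\alpha)(X-\beta)$ is the Hecke polynomial of a Hilbert newform of parallel weight $\kappa$, at a good prime of norm $q$, if and only if $\alpha$ is a Weil integer of weight $\kappa-1$ and $\alpha\beta/q^{\kappa-1}$ is a root of unity.
\end{ithm}

We can also pass to higher rank. To do so we twist by a Hecke character and induce, which separates the Hodge--Tate numbers. This is a form of Harris' tensor product trick \cite{harris}. The character is chosen so that it does not disturb the local component (see Theorem \ref{rank}).

\begin{ithm}\label{thmD}
Suppose that $[k:\Q_p]$ is even and that $\chi_1,\dots,\chi_g$ are Weil characters. Then $\sigma(\chi_1)\boxplus\dots\boxplus\sigma(\chi_g)$ is a local component of a conjugate self-dual cuspidal automorphic representation of $\GL_{2g}$ of weight $0$ over an imaginary CM field.
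\end{ithm}

We should say what is not proved. The global field depends on the local data, and we obtain nothing over a fixed field such as $\Q$. We do not decide whether the excluded representations of $\PGL_2(\Q_p)$ are components of forms that occur on no Shimura curve. Theorem \ref{thmD} gives a sufficient condition only.

Section \ref{local} contains the local construction. In section \ref{global} we globalize it and recall the potential automorphy theorem that we need. Theorems \ref{thmA} and \ref{thmB} are proved in section \ref{mainsec}, and Theorems \ref{thmC} and \ref{thmD} in section \ref{higher}. Some facts about fields and characters are collected in an appendix.

\subsection*{Notation}
We regard $\Qbar$ as a subfield of $\C$ and write $c$, or a bar, for complex conjugation. The absolute Galois group of a field $F$ is $G_F$, and $\epsilon_l$ is the cyclotomic character, whose Hodge--Tate number we take to be $-1$. The idele norm is $\|\cdot\|$.

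We identify characters of $k^\times$ and of the Weil group $W_k$, with uniformizers corresponding to geometric Frobenius elements. If $\sigma$ is an irreducible smooth representation of $\GL_n(k)$ we put
\[ \CL(\sigma)=\rec(\sigma\otimes|\det|^{(1-n)/2}), \]
where $\rec$ is the local Langlands correspondence. Thus $\CL(\sigma(\chi))=\chi\oplus\chibar$. `Steinberg' allows an unramified twist. We call a Weil character $\chi$ {\em exceptional} if $k=\Q_p$ and $\chi=\chibar$. The representations excluded from Theorem \ref{thmA} are the $\sigma(\chi)$ with $\chi$ exceptional.

The terms `polarized', `totally odd', `regular', `weight $0$' and `weakly compatible system' have the meanings of sections 2.1 and 5.1 of \cite{blggt}. Let $\pi$ be a regular algebraic, polarizable, cuspidal automorphic representation of $\GL_n(\A_F)$ and let $\imath:\Qbar_l\to\C$ be an isomorphism. There is an associated representation $r_{l,\imath}(\pi)$ of $G_F$, and for $v\nmid l$
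\[ \imath\WD(r_{l,\imath}(\pi)|_{G_{F_v}})^{\text{F-ss}}\cong\CL(\pi_v), \tag{LG} \]
both sides being pure. This is the work of many people, for which see Theorem 2.1.1 of \cite{blggt}. For Hilbert modular forms the purity is due to Blasius \cite{blasius}.

A {\em Hilbert newform of weight $\kappa$} is a cuspidal representation $\pi$ of $\GL_2$ over a totally real field $F$, generated by a holomorphic form of parallel weight $\kappa$ and normalized to have Hodge--Tate numbers $\{0,\kappa-1\}$. At a good prime $v$ its Hecke polynomial is the characteristic polynomial of Frobenius on $\CL(\pi_v)$. We say that $\pi$ {\em occurs on a Shimura curve} if $[F:\Q]$ is odd or if $\pi$ is square integrable at some finite place.

Let $E\subset\Qbar$ be a totally real number field. An abelian variety $A$ has {\em real multiplication by $E$} if $\dim A=[E:\Q]$ and we are given a homomorphism $\CO_E\to\End(A)$. We then write $r_{l,\imath}(A)$ for the two dimensional Galois representation obtained from the geometric $H^1(A,\Q_l)$ by extending scalars along $\imath^{-1}:E\otimes\Q_l\to\Qbar_l$. It is unchanged if we replace $A$ by $A\otimes_{\CO_E}\CO_{E'}$ for a totally real extension $E'/E$, or by $A\otimes_{\CO_E}\ga$ for a fractional ideal $\ga$.

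\tableofcontents

\section{Abelian varieties over local fields.}\label{local}

\subsection{The special fibre.}

Throughout section \ref{local} we fix a Weil character $\chi$ which is not exceptional. Write $q=p^f$ and $d=[k:\Q_p]$. Choose a uniformizer $\varpi$ and set $\alpha=\chi(\varpi)$. Let $k'/k$ be the abelian extension with norm group $\varpi^\Z\times\ker(\chi|_{\CO_k^\times})$. It is totally ramified, and we put $\Gamma=\Gal(k'/k)$. Then $\chi$ is the product of a character $\chi_0$ of $\Gamma$ and the unramified character taking $\varpi$ to $\alpha$.

\begin{lem}\label{ht}
There are an imaginary CM field $M\subset\Qbar$ containing the values of $\chi$, an abelian variety $A_0/\F_q$ of dimension $[M:\Q]/2$, and a homomorphism $\CO_M\to\End(A_0)$ which takes $\alpha$ to the Frobenius endomorphism.
\end{lem}

\begin{proof}
By \cite{honda}, \cite{tateht} there is a simple abelian variety $B/\F_q$ with Frobenius $\alpha$. The algebra $\Delta=\End(B)\otimes\Q$ is a central division algebra over $\Q(\alpha)$, split at all finite places not above $p$. If $e$ is its index, then $2\dim B=e[\Q(\alpha):\Q]$.

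The values of $\chi$ lie in an imaginary CM field. Composing it with a field given by Lemma \ref{fields}, we obtain an imaginary CM field $M$ all of whose local degrees over $\Q(\alpha)$ at places above $p$ are divisible by $e$. Then $M$ splits $\Delta$. Hence it embeds over $\Q(\alpha)$ in $M_s(\Delta)$, where $s=[M:\Q(\alpha)]/e$. A suitable abelian variety isogenous to $B^s$ has an action of $\CO_M$, and we take this to be $A_0$.
\end{proof}

Fix $M$ and $A_0$, and let $E$ be the maximal totally real subfield of $M$. We let $M$ act on the cohomology of $A_0$ by pull-back.

\subsection{Choosing a Hodge filtration.}

Let $k_0=W(\F_q)[1/p]$ and
\[ D=H^1_{\mathrm{cris}}(A_0/W(\F_q))[1/p]. \]
This is free of rank one over $M\otimes_\Q k_0$, and its Frobenius $\varphi$ satisfies $\varphi^f=\alpha$. Let $\Gamma$ act on $D$ through $\chi_0:\Gamma\to M^\times$, and set
\[ D_k=(D\otimes_{k_0}k')^\Gamma. \]
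By Hilbert's Theorem 90 this is free of rank two over $E\otimes_\Q k$. A free submodule $\CF\subset D_k$ of rank one makes $D$ a filtered $(\varphi,\Gamma)$-module with an action of $E$: we take $\Fil^0=D_k$, $\Fil^1=\CF$ and $\Fil^2=0$.

\begin{lem}\label{wa}
For some choice of $\CF$ the module $D$ is weakly admissible.
\end{lem}

\begin{proof}
We have $D\otimes_{\Q_p}\Qbar_p=\bigoplus_jD_j$, where $j$ runs over the embeddings $E\to\Qbar_p$. It is enough to make each $D_j$ weakly admissible. For an embedding $\tau:k\to\Qbar_p$ over $\Q_p$, write $D_{j,\tau}$ for the $(j,\tau)$-component of $D_k\otimes_{\Q_p}\Qbar_p$. It is a plane, and $\CF$ determines a line $\CF_{j,\tau}$ in it.

Normalize the valuation of $\Qbar_p$ by $\ord(q)=1$. The Hodge and Newton numbers of $D_j$ agree, because $\alpha\overline\alpha=q$. Let $D'\subset D_j$ be a $k_0\otimes\Qbar_p$-submodule of rank one which is stable under $\varphi$ and $\Gamma$. It determines lines $D'_\tau\subset D_{j,\tau}$, and $\varphi^f$ acts on it by a conjugate $\alpha'$ of $\alpha$. Weak admissibility amounts to the inequalities
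\begin{equation}\label{ineq}
\#\{\tau:\ \CF_{j,\tau}=D'_\tau\}\leq d\ord(\alpha')
\end{equation}
for all such $D'$. (See for instance section 3 of \cite{bs}.)

The possible $\CF$ are the $\Q_p$-points of the rational variety $Y=\Res_{E\otimes k/\Q_p}\mathbb{P}(D_k)$. They are therefore Zariski dense in
\[ Y_{\Qbar_p}=\prod_{j,\tau}\mathbb{P}(D_{j,\tau}). \]
So we need only show that (\ref{ineq}) holds on a non-empty Zariski open subset of this product.

The submodules $D'$ correspond to the lines stable under $\varphi^f$ and $\Gamma$ in the component of $D_j$ at one embedding of $k_0$. These operators act on that component through the two embeddings of $M$ above $j$.

If $\chi\neq\chibar$ it follows that there are just two submodules $D'$. We ask that $\CF_{j,\tau}\neq D'_\tau$ for both of them and for all $\tau$. Then (\ref{ineq}) holds because $\alpha'$ is integral.

If $\chi=\chibar$, the submodules $D'$ form a projective line, which $D'\mapsto D'_\tau$ identifies with $\mathbb{P}(D_{j,\tau})$ for each $\tau$. We ask that the $d$ points of this line given by the $\CF_{j,\tau}$ be distinct. Then the left side of (\ref{ineq}) is at most $1$, while the right side is $d/2$. As $\chi$ is not exceptional, $d\geq2$.
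\end{proof}

\subsection{Lifting and descent.}

\begin{prop}\label{localav}
There is an abelian variety $A/k$ with real multiplication by $E$ such that $\imath\WD(r_{l,\imath}(A))\cong\chi\oplus\chibar$ for all $l\neq p$ and all $\imath$.
\end{prop}

\begin{proof}
Take $\CF$ as in Lemma \ref{wa}. Weakly admissible modules are admissible \cite{cf}. So there is a representation $V$ of $G_k$ over $\Q_p$, with an action of $E$, which is crystalline over $k'$ and satisfies
\[ (V\otimes B_{\mathrm{cris}})^{G_{k'}}\cong D \]
compatibly with $\varphi$, $\Gamma$, $E$ and the filtration. Choose a lattice $T\subset V^\vee$ stable under $G_k$ and $\CO_E$. The filtration has its jumps at $0$ and $1$, so $V^\vee|_{G_{k'}}$ is the rational Tate module of a $p$-divisible group over $\CO_{k'}$ (Corollary 2.2.6 of \cite{kisincrys}). After an isogeny we obtain a $p$-divisible group $\CG/\CO_{k'}$ with Tate module $T$.

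By Tate's full faithfulness theorem \cite{tatepdiv}, the ring $\CO_E$ acts on $\CG$. The action of $G_k$ on $T$ descends the generic fibre of $\CG$ to $k$. By the same theorem, the descent datum extends to an action of $\Gamma$ on $\CG$ covering its action on $\Spec\CO_{k'}$. As $k'/k$ is totally ramified, $\Gamma$ acts $\F_q$-linearly on the special fibre $\CG_0$.

The crystalline comparison identifies the rational contravariant Dieudonn\'e module of $\CG_0$ with $D$. It is functorial, so it respects the actions of $\CO_E$ and $\Gamma$. This gives a quasi-isogeny between $\CG_0$ and $A_0[p^\infty]$, under which $\gamma\in\Gamma$ corresponds to $\chi_0(\gamma)$. Change $A_0$ by a $p$-power isogeny so that it becomes an isomorphism. The elements of $\CO_E$ and of $\chi_0(\Gamma)$ preserve the $p$-divisible group and the prime-to-$p$ Tate modules of the new $A_0$, so they are still endomorphisms. The Serre--Tate theorem now gives a formal abelian scheme $\mathfrak{A}/\CO_{k'}$ lifting $A_0$, with an action of $\CO_E$ and a commuting semilinear action of $\Gamma$.

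To algebraize $\mathfrak{A}$, choose an $\CO_E$-linear polarization $\lambda_0$ of $A_0$. One exists over $\overline{\F}_q$ by section 1 of \cite{rapoport}, and the sum of its Galois conjugates is defined over $\F_q$. It gives an alternating pairing on $D\otimes_{k_0}k'$ for which the elements $b\in E\otimes k'$ are self-adjoint. Hence
\[ \langle bx,x\rangle=\langle x,bx\rangle=-\langle bx,x\rangle, \]
and so the cyclic submodule $\CF\otimes_kk'$ is maximal isotropic. Thus $\lambda_0$ respects the filtrations. By the full faithfulness of Fontaine's functor and Tate's theorem, some $p^N\lambda_0$ lifts to $\CG$, and hence to $\mathfrak{A}$. By Grothendieck's existence theorem, $\mathfrak{A}$ and the actions on it come from a projective abelian scheme over $\CO_{k'}$. The action of $\Gamma$ descends its generic fibre to an abelian variety $A/k$ with real multiplication by $E$.

For $l\neq p$, specialization identifies $H^1(A_{\overline k},\Q_l)$ with $H^1(A_{0,\overline{\F}_q},\Q_l)$, which is free of rank one over $M\otimes\Q_l$. An element of inertia with image $\gamma$ in $\Gamma$ acts by $\chi_0(\gamma)$. A geometric Frobenius element in $W_{k'}$ acts by $\alpha$. So $W_k$ acts through $\chi:W_k\to M^\times$. The two embeddings of $M$ in $\C$ which extend the inclusion of $E$ give the characters $\chi$ and $\chibar$.
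\end{proof}

\section{Abelian varieties over totally real fields.}\label{global}

\subsection{The moduli space.}

We refer to section 1 of \cite{rapoport} for the following facts. Let $E$ be any totally real field, with different $\gd$. Let $A$ be an abelian variety with real multiplication by $E$ over a field of characteristic $0$. Over an algebraic closure, the symmetric $\CO_E$-linear maps $A\to A^\vee$ form an invertible $\CO_E$-module $\gc(A)$, on which the polarizations define a notion of positivity. The Galois group acts on $\gc(A)$ through totally positive units of finite order, hence trivially.

Write $\delta(A)$ for the class of $\gc(A)\gd$ in the narrow class group of $E$. Over $\C$ it is the inverse of the class of $\bigwedge^2_{\CO_E}H_1(A,\Z)$. Consequently
\begin{equation}\label{delta}
\delta(A\otimes\CO_{E'})=\delta(A)\CO_{E'}\qquad\text{and}\qquad\delta(A\otimes\ga)=\delta(A)[\ga]^{-2}.
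\end{equation}

Consider the moduli problem over $\Q$ of triples $(A,\lambda,\omega)$, where
\begin{itemize}
\item $A$ is an abelian scheme with real multiplication by $E$;
\item $\lambda$ is a positive isomorphism $\gd^{-1}\to\gc(A)$;
\item and $\omega$ is a generator of $\Lie A$ over $E\otimes\CO$, where $\CO$ is the structure sheaf of the base.
\end{itemize}
In characteristic $0$ such a triple has no automorphisms. So this problem is represented by a smooth quasi-projective variety $X_E/\Q$, the quotient of the corresponding space with level $3$ structure by a free action of a finite group. The manifold $X_E(\C)$ is a quotient by $\SL_2(\CO_E)$ of an $(E\otimes\C)^\times$-bundle over a product of upper half planes. Hence $X_E$ is geometrically connected. An abelian variety $A$ over a field $K$ of characteristic $0$ comes from a point of $X_E(K)$ as soon as $\delta(A)=1$.

\begin{lem}\label{points}
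Let $\chi_1,\dots,\chi_r$ be Weil characters of $k^\times$, none of them exceptional. Then there are a totally real field $E$ and points $x_i\in X_E(k)$ whose abelian varieties $A_{x_i}$ satisfy $\imath\WD(r_{l,\imath}(A_{x_i}))\cong\chi_i\oplus\chibar_i$ for all $l\neq p$.
\end{lem}

\begin{proof}
Proposition \ref{localav} gives abelian varieties $A_i$, and after enlarging the fields we may suppose that they all have real multiplication by the same $E$. Represent $\delta(A_i)$ by a prime ideal $\gp_i$, and replace $E$ by a totally real quadratic extension in which all the $\gp_i$ ramify. By (\ref{delta}) each $\delta(A_i)$ becomes a square $[\ga_i]^2$, and then $\delta(A_i\otimes\ga_i)=1$.
\end{proof}

The next lemma is a special case of a theorem of Kisin \cite{kisinlc}. We recall the short argument.

\begin{lem}\label{const}
Let $K$ be a finite extension of $\Q_{p'}$ for a prime $p'\neq l$. Then the isomorphism class of the representation $r_{l,\imath}(A_x)$ of $G_K$ is a locally constant function of $x\in X_E(K)$.
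\end{lem}

\begin{proof}
The local ring of the rigid analytic space attached to $X_E/K$ at $x$ is henselian. So $x$ has a neighbourhood which is a closed polydisc, with Tate algebra $R$, over which the $l$-torsion of the universal abelian scheme is pulled back from $K$. The fundamental group of $\Spec(R\otimes_K\overline K)$ then acts on the $l$-adic Tate module through a pro-$l$ group. But $R\otimes_K\overline K$ has trivial Picard group and its units are $l$-divisible, so it has no connected \'etale $\Z/l\Z$-covers. Hence this action is trivial. Thus the Tate module over $R$, with its action of $\CO_E$, is pulled back from $K$.
\end{proof}

\subsection{Globalization.}

We will use the theorem of Moret-Bailly \cite{mb} in the following form (see also Proposition 3.1.1 of \cite{blggt}).

\begin{thm}\label{mb}
Let $N/K$ be a Galois extension of number fields, let $S$ be a finite set of places of $K$, and let $Z/K$ be a smooth geometrically connected variety. For $v\in S$ let $\Omega_v\subset Z(K_v)$ be non-empty and open. Then there are a finite extension $K'/K$, linearly disjoint from $N$, in which every $v\in S$ splits completely, and a point of $Z(K')$ which lies in $\Omega_v$ at every place above each $v\in S$.
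\end{thm}

From now on fix distinct primes $l$ and $l_0$, both different from $p$, and an isomorphism $\imath:\Qbar_l\to\C$.

\begin{prop}\label{glob}
Suppose that we are given the following data.
\begin{itemize}
\item A totally real field $F_0$, a place $v_0$ with $F_{0,v_0}=k$, and a finite Galois extension $N/F_0$.
\item A product $\CC$ of totally real fields, of total degree $r$, in each of which $p$ splits completely. Let $j_1,\dots,j_r$ be the homomorphisms $\CC\to\Q_p$.
\item Weil characters $\chi_1,\dots,\chi_r$ of $k^\times$, none of them exceptional.
\end{itemize}
Then there are a finite totally real extension $F_1/F_0$ linearly disjoint from $N$, a place $v_1|v_0$ with $F_{1,v_1}=k$, and an abelian scheme $A$ over $F_1\otimes_\Q\CC$ with real multiplication by some field $E$, such that:
\begin{enumerate}
\item the pull-back $A_i$ of $A$ along $v_1\otimes j_i:F_1\otimes\CC\to k$ satisfies $\imath\WD(r_{l,\imath}(A_i))\cong\chi_i\oplus\chibar_i$;
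\item at every place of $F_1\otimes\CC$ above $l_0$, inertia acts on $r_{l,\imath}(A)$ unipotently and non-trivially.
\end{enumerate}
\end{prop}

\begin{proof}
Take $E$ and $x_1,\dots,x_r$ as in Lemma \ref{points}, and let $Z$ be the base change to $F_0$ of $\Res_{\CC/\Q}(X_E\times\Spec\CC)$. It is smooth and geometrically connected, and $Z(k)=X_E(k)^r$. By Lemma \ref{const}, condition (1) holds on an open neighbourhood $\Omega_{v_0}$ of $(x_1,\dots,x_r)$.

Let $B/\Q$ be an elliptic curve with multiplicative reduction at $l_0$. Then $\delta(B\otimes\CO_E)=1$, so $B\otimes\CO_E$ gives a point of $X_E(\Q)$, and hence a point $y\in Z(F_0)$. For each place $u|l_0$ of $F_0$, Lemma \ref{const} gives an open neighbourhood $\Omega_u$ of $y$ on which condition (2) holds. For $u|\infty$ let $\Omega_u=Z(\R)$, which contains $y$. Now apply Theorem \ref{mb}.
\end{proof}

\begin{lem}\label{system}
Let $F$ be totally real, and let $A/F$ be an abelian variety with real multiplication by $E$ which satisfies condition (2) of Proposition \ref{glob}. Then the $\lambda$-adic components $\rho_\lambda$ of $H^1(A_{\overline F})$, for $\lambda$ a prime of $E$, form a totally odd, polarized weakly compatible system, with multiplier the inverse cyclotomic character and Hodge--Tate numbers $\{0,1\}$. If $\lambda\nmid l_0$, then $\rho_\lambda$ is absolutely irreducible on every open subgroup of $G_F$.
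\end{lem}

\begin{proof}
The compatibility is standard. The Weil pairing shows that $\det\rho_\lambda$ is the inverse cyclotomic character, so $\rho_\lambda$ is symplectic with totally odd multiplier. The Hodge--Tate numbers are $\{0,1\}$ because $\Lie A$ is free of rank one over $E\otimes F$.

At a place above $l_0$, the toric part of the potential semistable reduction of $A$ is non-zero. Its rational character group is an $E$-vector space, so the reduction is totally toric. Hence, for $\lambda\nmid l_0$, the image under $\rho_\lambda$ of any open subgroup contains a non-trivial unipotent element. This image acts semisimply by Faltings' theorem \cite{faltings}. As $\rho_\lambda$ has dimension two, it acts absolutely irreducibly.
\end{proof}

\subsection{Potential automorphy.}

Potential automorphy theorems enlarge the ground field, and with it the completion. For a single place this can be undone by a familiar descent. (In dimension two, Snowden has shown in section 8 of \cite{snowden} that one can even keep finitely many places split.)

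\begin{prop}\label{pa}
Let $K_1$ be a totally real (resp.\ imaginary CM) field, $v_1$ a finite place and $N/K_1$ a finite Galois extension. Let $\CR_1,\dots,\CR_r$ be regular, totally odd, polarized weakly compatible systems of representations of $G_{K_1}$, and let $\rho_i$ be an $l$-adic member of $\CR_i$. Suppose that all their members of residue characteristic other than $l_0$ remain absolutely irreducible over every finite extension of $K_1$ linearly disjoint from $N$.

Then there are a finite totally real (resp.\ CM) extension $K/K_1$, a place $v|v_1$ with $K_v=K_{1,v_1}$, and regular algebraic, polarizable, cuspidal automorphic representations $\pi_i$ over $K$ with $r_{l,\imath}(\pi_i)\cong\rho_i|_{G_K}$.
\end{prop}

\begin{proof}
Theorem 5.4.1 of \cite{blggt} states that finitely many regular, irreducible, totally odd, polarized weakly compatible systems become automorphic over a common finite Galois totally real (resp.\ CM) extension $K'/K_1$, which may be taken linearly disjoint from $N$. Choose a place $v'$ of $K'$ above $v_1$. Let $K$ be its decomposition field and let $v=v'|_K$. Then $K_v=K_{1,v_1}$, and $K'/K$ is soluble.

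Lemma 2.2.2 of \cite{blggt} states that a polarized representation which becomes automorphic, and stays irreducible, over a soluble Galois totally real or CM extension is itself automorphic. We apply this to each $\rho_i|_{G_K}$.
\end{proof}

\section{The main theorems.}\label{mainsec}

\subsection{Necessary conditions.}

Both lemmas of this subsection are essentially known. The proof of the second is that of Coleman and Edixhoven \cite{ce}.

\begin{lem}\label{nec}
Let $\pi$ be a Hilbert newform of weight $\kappa\geq2$ and let $v$ be a prime of norm $q$. If $\pi_v$ is not essentially square integrable, then $\CL(\pi_v)$ is a sum of two characters which take uniformizers to Weil integers of weight $\kappa-1$.
\end{lem}

\begin{proof}
As $\pi_v$ is generic it is a principal series representation. Let $\chi$ be one of the two characters in $\CL(\pi_v)$ and let $\varpi$ be a uniformizer. By purity, $\chi(\varpi)$ is an algebraic number all of whose conjugates have absolute value $q^{(\kappa-1)/2}$.

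By Lemma \ref{gw} we may twist $\pi$ by a character of finite order so as to make $\chi$ unramified, without changing $\chi(\varpi)$. Then $\chi(\varpi)$ is a root of $X^2-a_vX+\zeta q^{\kappa-1}$, where $a_v$ is the Fourier coefficient of the newform at $v$ and $\zeta$ is zero or a root of unity. The coefficients $a_v$ are algebraic integers (section 2 of \cite{shimura}), so $\chi(\varpi)$ is one too.
\end{proof}

\begin{lem}\label{exc}
Let $\pi$ be a Hilbert newform of weight two and trivial central character which occurs on a Shimura curve. If $F_v=\Q_p$, then $\pi_v$ is not of the form $\eta\boxplus\eta$.
\end{lem}

\begin{proof}
Suppose that it is. Then $\eta^2=1$, and after a quadratic twist we may assume that $\eta=1$. Let $E$ be the field of Hecke eigenvalues and $a\in E$ the eigenvalue of $T_v$, so that $a^2=4p$. The Jacobian of a Shimura curve has an isogeny factor $A/F$ with real multiplication by $E$ and $r_{l,\imath}(A)\cong r_{l,\imath}(\pi)$, and $A$ has good reduction at $v$ \cite{carayol2}.

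The Frobenius endomorphism $\Phi$ of the reduction satisfies $(\Phi-a/2)^2=0$. It is semisimple and commutes with $E$, so $\Phi=a/2$. Since $F_v=\Q_p$, the crystalline Frobenius on $H^1_{\mathrm{dR}}(A/\Q_p)$ is therefore multiplication by $a/2$, and it preserves $\Fil^1$. Then $\Fil^1$ is a subobject of Newton slope $1/2$ and Hodge slope $1$. This contradicts weak admissibility.
\end{proof}

\subsection{Local components in weight two.}

For the application to Shimura curves we need to treat several characters over the same field.

\begin{thm}\label{several}
Let $F_0$ be a totally real field with a place $v_0$ such that $F_{0,v_0}=k$. Let $\chi_1,\dots,\chi_r$ be Weil characters of $k^\times$, none of them exceptional. Then there are a finite totally real extension $F/F_0$, a place $v|v_0$ with $F_v=k$, and Hilbert newforms $\pi_1,\dots,\pi_r$ over $F$ such that each $\pi_i$
\begin{enumerate}
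\item has weight two and trivial central character;
\item is Steinberg at every place above $l_0$;
\item and satisfies $\pi_{i,v}\cong\sigma(\chi_i)$.
\end{enumerate}
\end{thm}

\begin{proof}
Apply Proposition \ref{glob} with $\CC=\Q^r$. This gives a field $F_1$, a place $v_1$, and $r$ abelian varieties $A^{(i)}/F_1$. By Lemma \ref{system} we may apply Proposition \ref{pa} to their compatible systems, with $N=F_1$. We obtain $F$, $v$ and cuspidal representations $\pi_i$ with
\[ r_{l,\imath}(\pi_i)\cong r_{l,\imath}(A^{(i)})|_{G_F}. \]
This representation has Hodge--Tate numbers $\{0,1\}$ and determinant $\epsilon_l^{-1}$, which gives (1). Assertions (2) and (3) follow from (LG) and the two conclusions of Proposition \ref{glob}.
\end{proof}

\begin{thm}\label{main}
Let $\sigma$ be an irreducible smooth representation of $\PGL_2(k)$. Unless $\sigma\cong\sigma(\chi)$ with $\chi$ exceptional, the three conditions of Theorem \ref{thmA} are equivalent. If $\chi$ is exceptional, then $\sigma(\chi)$ is not a component of any Hilbert newform of weight two and trivial central character which occurs on a Shimura curve.
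\end{thm}

\begin{proof}
The last assertion is Lemma \ref{exc}, and it is clear that (3) implies (2).

Suppose that (2) holds and that $\sigma$ is not square integrable. By Lemma \ref{nec} we have $\CL(\sigma)=\chi\oplus\chi'$ with $\chi$ a Weil character. The central character is trivial, so $\chi'=\chi^{-1}|\cdot|^{-1}=\chibar$. This gives (1).

Suppose that (1) holds, and choose a totally real field $F_0$ with $F_0\otimes\Q_p\cong k$ (Lemma \ref{fields}). If $\sigma\cong\sigma(\chi)$, then (3) follows from Theorem \ref{several}. If $\sigma$ is square integrable we use Theorem 1B of \cite{clozel}. It provides a cuspidal representation of $\PGL_2(\A_{F_0})$ with prescribed discrete series at the infinite places and at finitely many finite places. We prescribe weight two at infinity, $\sigma$ above $p$, and the Steinberg representation above $l_0$.
\end{proof}

\subsection{Shimura curves.}

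Let $F\neq\Q$ be totally real, let $B/F$ be a quaternion algebra split at exactly one infinite place, and let $G$ be the adjoint group of $B^\times$. By a {\em Shimura curve} we mean the canonical model $Y_U/F$ of
\[ G(F)\backslash(\C-\R)\times G(\A_F^\infty)/U, \]
where $U=\prod U_w$ is a compact open subgroup. We will use the following properties (see \cite{carayol1} and \cite{carayol2}).
\begin{itemize}
\item The geometric components of $Y_U$ are indexed by the quotient of $(\A_F^\infty)^\times$ by the squares, the totally positive elements of $F^\times$, and the reduced norms from $U$.
\item If $B$ is split at $v$ and $U_v=\PGL_2(\CO_{F_v})$, then $Y_U$ has good reduction at $v$. (This is proved for small level. The general case follows because the quotient of a smooth relative curve by a finite group is smooth.)
\item Suppose that $\pi$ has weight two and trivial central character, and has a Jacquet--Langlands transfer $\pi^B$ to $G$. Then $H^1(Y_{U,\overline F},\Qbar_l)$ contains $r_{l,\imath}(\pi)$ with multiplicity $\dim(\pi^{B,\infty})^U$.
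\end{itemize}

\begin{thm}\label{shimura}
Let $A$ be a non-zero abelian variety over $\F_q$, and let $k$ be a $p$-adic field with residue field $\F_q$. If $k=\Q_p$, assume that $\pm\sqrt p$ are not Frobenius eigenvalues of $A$. Then there are a geometrically connected Shimura curve $Y_U/F$ and a place $v$ of good reduction, with $F_v\cong k$, such that $A$ is an $\F_q$-isogeny factor of the Jacobian of the reduction of $Y_U$ at $v$.
\end{thm}

\begin{proof}
Put $m=2\dim A$, and let $\alpha_1,\dots,\alpha_m$ be the Frobenius eigenvalues of $A$. Apply Theorem \ref{several}, with some $F_0\neq\Q$, to the unramified characters taking a uniformizer to the $\alpha_i$. We obtain $F$, $v$ and $\pi_1,\dots,\pi_m$. Choose a place $u|l_0$ of $F$. Let $B$ be the quaternion algebra which is split at exactly one chosen infinite place and at all finite places other than $u$. Each $\pi_i$ transfers to $G$, since it is Steinberg at $u$.

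Choose a non-empty finite set $Q$ of primes which generates the narrow class group of $F$, and which contains neither $v$ nor any prime at which some $\pi_i$ ramifies. Define $U$ as follows.
\begin{itemize}
\item If $B$ ramifies at $u$, then $U_u$ is the image of the units of the maximal order.
\item If $w\in Q$, then $U_w$ is generated by the image of $\Gamma_0(w^{2m-1})$ and its Atkin--Lehner element.
\item Otherwise $U_w$ is the image of $\Gamma_0(w^{n_w})$, where $n_w$ is the largest of the conductor exponents of the $\pi_{i,w}$.
\end{itemize}
The reduced norms from $U$ include all units and, modulo squares, a uniformizer at each $w\in Q$. Hence $Y_U$ is geometrically connected. It has good reduction at $v$ because $n_v=0$.

For $w\notin Q$ the representation $\pi_{i,w}^B$ has a non-zero $U_w$-fixed vector. For $w\in Q$ the $\Gamma_0(w^{2m-1})$-invariants of $\pi_{i,w}$ have a basis of $2m$ oldvectors, which the Atkin--Lehner element interchanges in pairs. So the $U_w$-invariants have dimension $m$.

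It follows that each $\alpha_i$ is a Frobenius eigenvalue of the Jacobian of the reduction, with multiplicity at least $m$. Thus the characteristic polynomial of $A$ divides that of the Jacobian, and the result follows from Theorem 1 of \cite{tateend}.
\end{proof}

Recall that curves $Y_j/\F_{q^2}$ of genus $g_j\to\infty$ satisfy $\limsup\#Y_j(\F_{q^2})/g_j\leq q-1$ \cite{dv}.

\begin{cor}\label{tower}
Let $A$ be a non-zero abelian variety over $\F_{q^2}$. There is a tower $\dots\to Y_1\to Y_0$ of smooth, projective, geometrically connected curves over $\F_{q^2}$, with $g_j\to\infty$ and $\#Y_j(\F_{q^2})/g_j\to q-1$, such that $A$ is an isogeny factor of the Jacobian of every $Y_j$.
\end{cor}

\begin{proof}
Apply Theorem \ref{shimura}, with some $k\neq\Q_p$, to the Weil restriction of $A$ to $\F_q$. Choose a prime $w\neq v$ with $U_w=\PGL_2(\CO_{F_w})$. Let $Y_j$ be the base change to $\F_{q^2}$ of the reduction at $v$ of the curve obtained by replacing $U_w$ with the image of $\Gamma_0(w^j)$. These curves are geometrically connected, their genera tend to infinity, and their Jacobians have $A$ as an isogeny factor. Since $G$ is adjoint, the supersingular points are all defined over $\F_{q^2}$, and Ihara's inequality \cite{ihara} gives $\#Y_j(\F_{q^2})\geq(q-1)(g_j-1)$.
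\end{proof}

\section{Higher weight and higher rank.}\label{higher}

\subsection{Hecke polynomials in any weight.}

The construction in this subsection is a variant of Honda's, with the degree of $k$ used to absorb the denominators of the slopes. Compare the discussion of reflex fields in \cite{cco}. Fix a valuation $\ord$ of $\Qbar$ above $p$ with $\ord(q)=1$.

\begin{thm}\label{weight}
Let $\kappa\geq2$ and put $w=\kappa-1$. For $\alpha,\beta\in\C$ the following are equivalent.
\begin{enumerate}
\item $(X-\alpha)(X-\beta)$ is the Hecke polynomial of a Hilbert newform of weight $\kappa$ at a good prime $v$ of norm $q$.
\item $\alpha$ is a Weil integer of weight $w$ and $\alpha\beta/q^w$ is a root of unity.
\end{enumerate}
If they hold, the completion at $v$ may be taken to be any $k$ with residue field $\F_q$ such that $[k:\Q_p]\ord(\alpha')/w\in\Z$ for all conjugates $\alpha'$ of $\alpha$.
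\end{thm}

\begin{proof}
That (1) implies (2) follows from Lemma \ref{nec}, as the nebentypus has finite order.

Assume (2), let $k$ be as in the last assertion, and put $d=[k:\Q_p]$. Let $M\subset\Qbar$ be a Galois CM field containing $\alpha$ and an imaginary quadratic field in which $p$ splits. Let $L_0\subset M$ be the decomposition field of $\ord$, and $\gp_0$ the prime of $L_0$ defined by $\ord$. Then $L_0$ is imaginary CM and its completion at $\gp_0$ is $\Q_p$. For $\tau:L_0\to\Qbar$, choose $\gamma\in G_\Q$ extending $\tau$ and set
\[ s(\tau)=\ord(\gamma^{-1}\alpha). \]
This does not depend on $\gamma$. We have $0\leq s(\tau)\leq w$ and $s(c\tau)=w-s(\tau)$.

Choose a totally real $F_0$ with $F_0\otimes\Q_p\cong k$, and put $L=L_0\otimes_\Q F_0$. This is a CM field. It has a unique prime $\gp$ above $\gp_0$, and $L_\gp=k$. Each $\tau$ has $d$ extensions to $L$, and $ds(\tau)/w$ is an integer between $0$ and $d$. So we can choose
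\[ m:\Hom(L,\Qbar)\to\{0,w\} \]
with $m(c\nu)=w-m(\nu)$, whose average over the extensions of each $\tau$ is $s(\tau)$. Let $\psi$ be a Hecke character of type $m$, as in Lemma \ref{hecke}, and let $\varpi$ be a uniformizer of $k$.

For the valuation $\ord\circ\gamma^{-1}$, the embedding of $L_0$ which induces $\gp_0$ is $\gamma|_{L_0}$. Hence Lemma \ref{hecke} shows that $\psi_\gp(\varpi)/\alpha$ has absolute value $1$ at every place of $\Qbar$. It is therefore a root of unity. The prime $c\gp$ is different from $\gp$, and $\psi\psi^c\|\cdot\|^w$ has finite order, so $\psi_{c\gp}(\varpi)/\beta$ is also a root of unity.

By Lemma \ref{gw} we may twist $\psi$ so that it is unramified at $\gp$ and $c\gp$, with values $\alpha$ and $\beta$ there. As $\psi\neq\psi^c$, its automorphic induction to the maximal totally real subfield of $L$ is cuspidal. Suitably normalized, it is a Hilbert newform of weight $\kappa$ with the required Hecke polynomial at the prime below $\gp$.
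\end{proof}

\subsection{Cuspidal representations of $\GL_{2g}$.}

\begin{thm}\label{rank}
Suppose that $d=[k:\Q_p]$ is even and that $\chi_1,\dots,\chi_g$ are Weil characters of $k^\times$. Then there are an imaginary CM field $K$, a place $v$ with $K_v\cong k$ which is split over the maximal totally real subfield, and a cuspidal automorphic representation $\Pi$ of $\GL_{2g}(\A_K)$, regular algebraic of weight $0$, such that $\Pi^c\cong\Pi^\vee$ and
\[ \Pi_v\cong\sigma(\chi_1)\boxplus\dots\boxplus\sigma(\chi_g). \]
\end{thm}

\begin{proof}
Using Lemma \ref{fields}, choose
\begin{itemize}
\item a totally real field $F_0$ with $F_0\otimes\Q_p\cong k$;
\item a totally real cyclic extension $C/\Q$ of degree $g$ in which $p$ splits completely;
\item and an imaginary quadratic field $K_0$ in which $p$ splits.
\end{itemize}
Then $L=K_0\otimes C\otimes F_0$ is a CM field, with a unique prime above each $p$-adic prime of $K_0C$.

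We first construct the character. Choose a bijection $b:\Hom(C,\Qbar)\to\{0,\dots,g-1\}$. Attach signs to the embeddings of $K_0$ and of $F_0$ so that, for each field, half the signs are positive. This is where we use that $d$ is even. For $\nu:L\to\Qbar$ put
\[ m(\nu)=\begin{cases} b(\nu|_C)&\text{if $\nu|_{K_0}$ and $\nu|_{F_0}$ have the same sign,}\\ g-1-b(\nu|_C)&\text{otherwise.}\end{cases} \]
Then $m(c\nu)=g-1-m(\nu)$, and the average of $m$ over the extensions of any embedding of $K_0C$ is $(g-1)/2$. Let $\psi$ be a Hecke character of type $m$. By Lemma \ref{hecke}, the character $\psi_\gp|\cdot|^{(g-1)/2}$ has finite order for every $\gp|p$, and by Lemma \ref{gw} we may suppose it to be trivial. Set
\[ \theta=\|\cdot\|^{1-g}\psi/\psi^c. \]
This character has type $2m$, satisfies $\theta\theta^c=\|\cdot\|^{2-2g}$, and has $\theta_\gp=|\cdot|^{1-g}$ for all $\gp|p$.

No $\chi_i$ is exceptional, as $k\neq\Q_p$. Apply Proposition \ref{glob} with $\CC=C$ and $N=F_0C$. We obtain $F_1$, $v_1$ and an abelian variety $A$ over the field $F_1C$. Put $K_1=K_0F_1$ and $L_1=K_1C$, so that $L_1/K_1$ is cyclic of degree $g$. Define
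\[ \rho=r_{l,\imath}(A)|_{G_{L_1}}\otimes r_{l,\imath}(\theta)|_{G_{L_1}},\qquad R=\Ind_{G_{L_1}}^{G_{K_1}}\rho. \]
The representation $R$ is a member of a weakly compatible system. It has the following properties, the first three of which hold equally for the other members of residue characteristic different from $l_0$.
\begin{itemize}
\item Its Hodge--Tate numbers are $\{0,1,\dots,2g-1\}$ at every embedding.

[Those of $\rho$ at $\nu$ are $2m(\nu)$ and $2m(\nu)+1$, and $m$ takes each of the values $0,\dots,g-1$ once on the extensions of an embedding of $K_1$.]

\item It remains irreducible over every finite extension of $K_1$ linearly disjoint from $L_1$.

[By Lemma \ref{system}, $\rho$ is irreducible on open subgroups. Its conjugates under $\Gal(L_1/K_1)$ have different Hodge--Tate numbers, so Mackey's criterion applies.]

\item It is polarized and totally odd, with multiplier $\mu=\epsilon_l^{1-2g}$.

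[Let $(\ ,\ )$ be the alternating pairing on $r=r_{l,\imath}(A)$. As $\det r(c)=-1$, the pairing $\langle x,y\rangle=(x,r(c)y)$ is symmetric. It satisfies $\langle\rho(h)x,\rho(chc)y\rangle=\mu(h)\langle x,y\rangle$ for $h\in G_{L_1}$. The formula
\[ \langle\phi,\phi'\rangle=\sum_{h\in G_{L_1}\backslash G_{K_1}}\mu(h)^{-1}\langle\phi(h),\phi'(chc)\rangle \]
then defines a perfect symmetric pairing on $R$ with the same property for $G_{K_1}$. Moreover $\mu$ is $-1$ on every complex conjugation.]

\item At a place of $K_1$ above $v_1$, which has completion $k$, we have
\[ \imath\WD(R)\cong\bigoplus_{i=1}^g(\chi_i\oplus\chibar_i)\otimes|\cdot|^{1-g}. \]

[This place splits completely in $L_1$. Use part (1) of Proposition \ref{glob} and the values of the $\theta_\gp$.]
\end{itemize}

Now apply Proposition \ref{pa} with $N=L_1$. We obtain $K$, $v$ and a cuspidal representation $\Pi$ with $r_{l,\imath}(\Pi)\cong R|_{G_K}$. The Hodge--Tate numbers show that $\Pi$ has weight $0$, and the multiplier shows that $\Pi^c\cong\Pi^\vee$. The place $v$ is split because $K$ contains $K_0$. Finally (LG) gives
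\[ \rec(\Pi_v)\cong\bigoplus_{i=1}^g(\chi_i\oplus\chibar_i)\otimes|\cdot|^{1/2}=\bigoplus_{i=1}^g\rec(\sigma(\chi_i)).\qedhere \]
\end{proof}

\appendix
\section{}

\subsection{Fields.}

\begin{lem}\label{fields}
For every finite extension $k/\Q_p$ there is a totally real field $F_0$ with $F_0\otimes\Q_p\cong k$. For every $g\geq1$ there is a totally real cyclic extension of $\Q$ of degree $g$ in which $p$ splits completely.
\end{lem}

\begin{proof}
By weak approximation there is a monic polynomial over $\Q$ which is $p$-adically close to the minimal polynomial of a generator of $k$, and close over $\R$ to a polynomial with distinct real roots. By Krasner's lemma it defines a suitable $F_0$.

For the second assertion, take a prime $p'$ which splits completely in $\Q(\zeta_{2g},p^{1/g})$. Then $p'\equiv1\bmod 2g$ and $p$ is a $g$-th power modulo $p'$. So the subfield of $\Q(\zeta_{p'})$ of degree $g$ has the required properties.
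\end{proof}

\subsection{Characters.}

The following is Lemma 4.1.1 of \cite{cht}.

\begin{lem}\label{gw}
Let $L$ be a number field and $S$ a finite set of places. Every continuous character of finite order of $\prod_{v\in S}L_v^\times$ extends to a continuous character of finite order of $\A_L^\times/L^\times$.
\end{lem}

Now let $L$ be an imaginary CM field, and let $m:\Hom(L,\Qbar)\to\Z$ satisfy $m(\nu)+m(c\nu)=w$ for all $\nu$. By \cite{weil} there is a Hecke character $\psi$ of $L$ {\em of type $m$}, meaning that $\psi_\infty(x)=\prod_\nu\nu(x)^{-m(\nu)}$. The Hodge--Tate numbers of $r_{l,\imath}(\psi)$ are the $m(\nu)$.

\begin{lem}\label{hecke}
Let $L_0$ be a subfield of $L$ and $\gp_0$ a prime of $L_0$ with completion $\Q_p$. Suppose that there is only one prime $\gp$ of $L$ above $\gp_0$. Let $q$ be its norm, let $\varpi$ be a uniformizer of $L_\gp$, and put $\xi=\psi_\gp(\varpi)$.
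\begin{enumerate}
\item The number $\xi$ is algebraic, is a unit away from $p$, and all its conjugates have absolute value $q^{w/2}$.
\item Let $\ord'$ be a valuation of $\Qbar$ above $p$ with $\ord'(q)=1$, and let $\tau$ be the unique embedding $L_0\to\Qbar$ for which $\ord'\circ\tau$ induces $\gp_0$. Then $\ord'(\xi)$ is the average of $m$ over the extensions of $\tau$ to $L$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\gp^h=(x)$ with $h\geq1$. The local components of $\psi$ have finite order on units, so the equation $\psi(x)=1$ gives
\[ \xi^h=\zeta\prod_\nu\nu(x)^{m(\nu)} \]
for some root of unity $\zeta$. Part (1) follows on pairing $\nu$ with $c\nu$. For part (2) put $d=[L:L_0]=[L_\gp:\Q_p]$. Then $\ord'(\nu(x))$ equals $h/d$ for the $d$ embeddings $\nu$ which extend $\tau$, and is $0$ for all the others.
\end{proof}

\end{document}
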